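\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}

\title{Delocalisation For Uniform Four-Colourings\\ of the Triangular Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Uniformly random proper four-colourings of the triangular lattice have long been predicted to be critical, with a rough two-component height function. We prove that the height function is delocalised and that the colouring has no long-range order, in every infinite-volume limit of the uniform measures on cylinders. The model is equivalent to the fully packed loop $O(2)$ model on the hexagonal lattice. We use no correlation inequality. Building on the track-exchange arguments of \cite{HM}, we compare the lattice with one that contains an additional track, whose angle we take to be complex.
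\end{abstract}

\section{Introduction}

\subsection{Motivation}

In a uniformly random proper colouring, any order that appears is produced by entropy alone. On the triangular lattice, three colours leave no local freedom, and the first interesting case is that of four colours. Baxter computed its entropy by the Bethe ansatz in 1970 \cite{Bax70}. Later work in physics \cite{HR,KH,KGN,MN} led to two predictions:
\begin{enumerate}
\item The two-component height function of the colouring is rough, and behaves at large scales like a Gaussian free field.
\item The colouring has no long-range order, and its correlations decay as a power of the distance.
\end{enumerate}
The model is a borderline case. It is the point $n=2$ of the fully packed loop $O(n)$ model on the hexagonal lattice, which is known to be ordered for large $n$ \cite{DPSS} and is expected to be ordered for every $n>2$.

For scalar height functions, delocalisation has been proved in many cases. These include square ice \cite{CPST,DHLRR}, Lipschitz functions \cite{GM} and the six-vertex model \cite{DKMO,GL}, for which even convergence to the free field is now available in a range of parameters \cite{DKLM}. All of these works rely on positive association. No such property is known for the two-component height function, and to our knowledge even the qualitative forms of the two predictions have remained open. General results for one-dimensional systems \cite{AL,AN,AGL} give alternatives between critical behaviour and the breaking of translation symmetry. They do not exclude the second possibility, which is what happens for large $n$.

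Hansen and Manolescu \cite{HM} recently proved universality for critical random-cluster models by using the star-triangle relation to rearrange the tracks of a rhombic tiling. Their argument rests on two facts: tracks can be moved past one another, and tracks that avoid a domain have no effect on the law inside it \cite[Sec.~2.5]{HM}.

In this paper, we apply these two facts to a single additional track whose angle has a large imaginary part. Such a track has no probabilistic meaning. However, moving it is a unitary operation close to the identity, and this turns out to be incompatible with a flat height function. We thereby prove the qualitative forms of both predictions.

\subsection{Main Result}

We begin with the definitions needed to state the result.

Let $e_1=1$, $e_2=e^{2\pi i/3}$ and $e_3=e^{4\pi i/3}$, and let $\bbT=\bbZ e_1+\bbZ e_2$ be the triangular lattice. An \textbf{edge colouring} assigns a colour in $\{1,2,3\}$ to each edge in such a way that every triangle sees all three colours. Identify these colours with the non-zero elements of $(\bbZ/2\bbZ)^2$. The edge colourings are then exactly the gradients of the proper \textbf{four-colourings} $\sigma:\bbT\to(\bbZ/2\bbZ)^2$. Given a random edge colouring, we recover $\sigma$ by choosing $\sigma(0)$ uniformly and independently.

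The \textbf{height function} $h:\bbT\to\bbT$ is defined by $h(0)=0$ and
\[
h(x+e_j)-h(x)=e_c\qquad\text{if the edge $\{x,x+e_j\}$ has colour $c$}.
\]
This is consistent because $e_1+e_2+e_3=0$. We write $\eta:\bbT\to\bbZ$ for the linear component of $h$ whose increments are $+1$, $-1$ and $0$ for the colours $1$, $2$ and $3$, respectively.

Let $\bbT_m$ be the cylinder $\bbT/\bbZ\, m(e_2-e_3)$. An edge colouring of $\bbT_m$ is \textbf{balanced} if its height function is single-valued. Consider the uniform measure on the balanced edge colourings of $\bbT_m$ that are periodic under $Ne_1$. We will see that it converges as $N\to\infty$ to a measure $\mu_m$. A \textbf{cylinder limit} is any subsequential weak limit $\mu$ of the $\mu_m$ as $m\to\infty$. Every cylinder limit is a Gibbs measure on the edge colourings of $\bbT$, invariant under translations and under permutations of the colours.

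Finally, set $\Lambda_n=\{je_1+ke_2: j,k\in\bbZ,\ |j|,|k|\le n\}$.

\begin{thm}\label{thm:main}
For every cylinder limit $\mu$ and every $K\ge 0$,
\[
\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\mu\big[\,|\eta(x)|\le K\,\big]\xrightarrow[n\to\infty]{}0 .
\]
In particular, the same holds with $h$ in place of $\eta$, and the average of $\mu[|h(x)|^2]$ over $\Lambda_n$ tends to infinity.
\end{thm}

The divergence is not caused by a tilt: Lemma~\ref{lem:Kempe} below shows that $\mu[\eta(x)^2]$ grows at most linearly in $|x|$.

\begin{cor}\label{cor:LRO}
For every cylinder limit $\mu$,
\[
\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\Big|\mu[\sigma(x)=\sigma(0)]-\tfrac14\Big|\xrightarrow[n\to\infty]{}0 .
\]
Consequently, the magnetisation of the four-colouring vanishes at every wave vector.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:Kempe}, the summand is at most $\frac34\mu[\eta(x)=0]$, so the display follows from Theorem~\ref{thm:main}. For any colour $s$, the covariance of $\ind[\sigma(x)=s]$ and $\ind[\sigma(y)=s]$ is $\frac14(\mu[\sigma(x)=\sigma(y)]-\frac14)$. Hence $|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}e^{i\langle k,x\rangle}(\ind[\sigma(x)=s]-\frac14)$ tends to $0$ in $L^2$, uniformly in $k$.
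\end{proof}

Our results are qualitative. We do not obtain the predicted logarithmic variance or power-law decay, and the convergence is only established on average over $x$. Nor do we treat Gibbs measures other than cylinder limits, or the two-point function of the edge colours.

\subsubsection*{Structure of the Paper}

Section~\ref{sec:background} collects background material: the star-triangle relation for colourings, the transfer operator of the cylinder, loop flips, and two standard facts on states of spin chains.

Section~\ref{sec:insertion} constructs the model with an additional track of complex angle. This is the only place where the star-triangle relation is used.

Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. If the height function were flat, it would have a well-defined level on each side of the additional track. We show that the two levels cannot differ by one unit, and that they must do so with positive probability.

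\section{Background}\label{sec:background}

\subsection{Tracks and the Star-Triangle Relation}

Let $V=\mathbb C^3$, with basis $|1\rangle,|2\rangle,|3\rangle$, and let $P$ be the operator on $V\otimes V$ that exchanges the two factors. Yang's matrix $R(z)=z-P$ satisfies the star-triangle, or Yang--Baxter, relation \cite{Yang}
\begin{equation}\label{eq:YB}
R_{12}(z-w)R_{13}(z)R_{23}(w)=R_{23}(w)R_{13}(z)R_{12}(z-w),\qquad z,w\in\mathbb C,
\end{equation}
where the subscripts indicate the tensor factors on which $R$ acts. One may think of $R(z)$ as a rhombus of angle $2\pi z/3$. Its relevance to the fully packed loop model was observed by Reshetikhin \cite{Res}, and is as follows.

Consider the rhombus with vertices $x$, $x+e_1$, $x+e_1+e_2$ and $x+e_2$, which consists of two triangles. Give the colours $c,a,c',a'$ to its bottom, right, top and left sides, respectively. The diagonal can be coloured, and then in a unique way, if and only if $c\ne a$ and $\{c',a'\}=\{c,a\}$. These are exactly the cases in which $\langle c',a'|R(1)|c,a\rangle$ is non-zero. This entry is $+1$ if $(c',a')=(c,a)$, and $-1$ if $(c',a')=(a,c)$.

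In $\bbT_m$, the two straight paths of length $m$ that start at $je_1$ in the directions $e_2$ and $e_3$ have the same endpoint. Their union is the $j$-th \textbf{cut}, and the colours along the two paths form a pair of words $a,b\in\{1,2,3\}^m$. The \textbf{content} of a word is the vector counting its letters of each colour. A colouring is balanced if and only if $a$ and $b$ have the same content, in which case we also call the pair $(a,b)$ balanced.

The region between the cuts $j-1$ and $j$ is the $j$-th \textbf{track}. It consists of $m$ rhombi as above, together with their mirror images in the real axis. We write $c_j$ for the colour of the edge $\{(j-1)e_1,je_1\}$, along which the two halves of the track meet.

Let $\calH=V^{\otimes m}$, with factors labelled $\hat 1,\dots,\hat m$ and with basis indexed by words. For a further copy of $V$, labelled $s$, and for $t\in\mathbb R$, define
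\[
L_s(t)=R_{s\hat m}(1+it)\cdots R_{s\hat 1}(1+it),\qquad
L_{cc'}(t)=\langle c'|L_s(t)|c\rangle\in\mathrm{End}(\calH).
\]
The operator $L_s(0)$ describes half of a track. We abbreviate $L_{cc'}(0)$ to $L_{cc'}$. Its action on a word can be pictured as follows: a \emph{carrier} of colour $c$ visits the letters in order and leaves with colour $c'$. It must differ from each letter that it meets, and it either passes the letter, with weight $1$, or exchanges colours with it, with weight $-1$.

\subsection{The Transfer Operator of the Cylinder}

Define linear maps on $\mathrm{End}(\calH)$ by
\[
\calE_t(Y)=\sum_{c,c'}L_{cc'}(t)\,Y\,L_{cc'}(t)^*,\qquad
\calE^{c}(Y)=\sum_{c'}L_{cc'}\,Y\,L_{cc'}^* .
\]
They preserve the cone of positive semidefinite operators.

\begin{lemma}\label{lem:primitive}
Some power of $\calE_0$ maps every non-zero positive semidefinite operator to a positive definite one.
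\end{lemma}

\begin{proof}
Write $L^{(j)}_{cc'}$ for the operator $L_{cc'}$ on words of length $j$. We first claim that
\begin{equation}\label{eq:onto}
\sum_{c'}L^{(j)}_{1c'}\big(V^{\otimes j}\big)=V^{\otimes j}.
\end{equation}
The transpose of $R(1)$ in its first factor is $1-|\Phi\rangle\langle\Phi|$, where $\Phi=\sum_c|c,c\rangle$. Its eigenvalues are $1$ and $-2$, so it is invertible. The transpose of $L_s(0)$ in the factor $s$ is a product of such operators, and is therefore invertible as well. It is the block matrix with $L^{(j)}_{cc'}$ in row $c$ and column $c'$. Surjectivity of its first row is \eqref{eq:onto}.

Next, let $\mathcal C$ be the smallest subspace of $\calH$ that contains the word $1^m$ and is stable under all the $L_{cc'}$. We show by induction on $j$ that $\mathcal C$ contains $1^{m-j}\otimes V^{\otimes j}$. Let $k=m-j\geq1$, $w\in V^{\otimes j}$ and $c\ne1$. A carrier of colour $c$ cannot exchange with any of the first $k-1$ letters of $1^k\otimes w$, since it would then meet a letter of its own colour. Hence
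\[
L_{cc'}(1^k\otimes w)=1^k\otimes L^{(j)}_{cc'}w\;-\;1^{k-1}\otimes c\otimes L^{(j)}_{1c'}w .
\]
Together with \eqref{eq:onto}, this proves the induction step. Thus $\mathcal C=\calH$.

Since $L_{22}1^m=1^m$, there is an $n$ such that the vectors $M1^m$ span $\calH$ as $M$ ranges over the products of exactly $n$ operators $L_{cc'}$. The adjoints $L_{cc'}^*$ form the same family of operators with the order of the letters reversed, so the vectors $M^*1^m$ span $\calH$ too.

Now let $v\ne0$, and decompose $v$ according to content. Among the non-zero components, choose one, $v_\kappa$, whose content $\kappa$ has the fewest $1$'s. Choose a product $M$ with $\langle 1^m,Mv_\kappa\rangle\ne0$. This product shifts all contents by the same vector, namely $(m,0,0)-\kappa$. It annihilates the other components of $v$, since their shifted contents would have a negative entry. So $Mv$ is a non-zero multiple of $1^m$.

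It follows that $\calE_0^n(|v\rangle\langle v|)$ dominates a positive multiple of $|1^m\rangle\langle1^m|$, and that $\calE_0^{2n}(|v\rangle\langle v|)$ is positive definite.
\end{proof}

By the Perron--Frobenius theorem for cones (see \cite{EH} or \cite[Ch.~1]{BP}), Lemma~\ref{lem:primitive} has the following consequences. The spectral radius $\lambda(0)$ of $\calE_0$ is an algebraically simple eigenvalue, and all other eigenvalues have smaller modulus. Moreover, the corresponding eigenvectors $\Omega$ of $\calE_0$ and $\Omega'$ of its adjoint are positive definite. We normalise them by $\tr(\Omega'\Omega)=1$.

For $g\in\SU(3)$, the operator $L_s(t)$ commutes with $g\otimes g^{\otimes m}$. By simplicity, $\Omega$ and $\Omega'$ commute with $g^{\otimes m}$. Taking $g$ diagonal shows that they lie in the span of the $|a\rangle\langle b|$ with $(a,b)$ balanced.

\begin{prop}\label{prop:cylinder}
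The limit $\mu_m$ exists and is ergodic under translation by $e_1$. For any colours $d_1,\dots,d_n$,
\begin{equation}\label{eq:row}
\mu_m[c_1=d_1,\dots,c_n=d_n]=\lambda(0)^{-n}\tr\big(\Omega'\,\calE^{d_1}\circ\cdots\circ\calE^{d_n}(\Omega)\big).
\end{equation}
Furthermore, with positive probability, all edges of a given cut have colour $3$.
\end{prop}

\begin{proof}
Fix balanced pairs $(a,b)$ and $(a',b')$ on the right and left cuts of a track, and a colour $c$ on the edge where its two halves meet on the real axis. The number of colourings of the track is
\begin{equation}\label{eq:count}
\sum_{c'}\big|\langle a'|L_{cc'}|a\rangle\,\langle b'|L_{cc'}|b\rangle\big|,
\end{equation}
because the words and $c$ determine the colour of the carrier at every step.

To remove the absolute values, view the carrier as a letter of the word, so that $L_{cc'}$ turns $ca$ into $a'c'$. Passing a letter transposes two distinct adjacent letters, while an exchange leaves the word unchanged. Hence, with $\inv$ denoting the number of inversions, a non-zero entry $\langle a'|L_{cc'}|a\rangle$ equals $(-1)^{m+\inv(ca)+\inv(a'c')}$. The difference $\inv(ca)-\inv(a)$ depends only on $c$ and the content of $a$, and similarly for $\inv(a'c')-\inv(a')$. For balanced pairs, every non-zero product in \eqref{eq:count} therefore has the sign
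\[
(-1)^{\inv(a)+\inv(b)}\,(-1)^{\inv(a')+\inv(b')} .
\]

Thus the counting matrix \eqref{eq:count} is conjugate to the restriction of $\calE^c$ to balanced pairs, by a diagonal matrix of signs that does not depend on $c$. In particular, the transfer matrix of the cylinder has a simple, strictly dominant eigenvalue. This gives convergence as $N\to\infty$, mixing, and \eqref{eq:row}. The probability in the last claim is $\langle 3^m|\Omega|3^m\rangle\langle 3^m|\Omega'|3^m\rangle>0$.
\end{proof}

\subsection{Loop Flips}

The edges of the dual hexagonal lattice that cross an edge of colour $1$ or $2$ form disjoint curves, which we call \textbf{loops}. The two colours alternate along each loop, and exchanging them along a finite loop gives another edge colouring. The following is a standard consequence.

\begin{lemma}\label{lem:Kempe}
For every cylinder limit $\mu$ and every $x\in\bbT$ at graph distance $d$ from $0$,
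\[
\mu[\eta(x)^2]\le d\qquad\text{and}\qquad\Big|\mu[\sigma(x)=\sigma(0)]-\tfrac14\Big|\le\tfrac34\,\mu[\eta(x)=0].
\]
\end{lemma}

\begin{proof}
It suffices to prove this for $\mu_m$ with $m$ large. By Proposition~\ref{prop:cylinder}, there are almost surely cuts coloured entirely with $3$ arbitrarily far in both directions. So all loops are finite. Flipping a finite loop preserves balance and preserves $\mu_m$. Given the edges of colour $3$, the loops are therefore coloured independently and uniformly.

Each loop separates the cylinder into two parts, and $\eta$ changes by the same amount $\pm1$ across all of its edges. Hence $\eta(x)$ is a sum of independent signs, one for each loop separating $0$ from $x$. There are at most $d$ such loops, which gives the first bound.

For the second, fix a path from $0$ to $x$, and let $\chi_c=(-1)^{k_c}$, where $k_c$ is the number of its edges not coloured $c$. Then
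\[
\ind[\sigma(x)=\sigma(0)]=\tfrac14(1+\chi_1+\chi_2+\chi_3),
\]
and the three $\chi_c$ have the same mean. Flipping a separating loop changes the sign of $\chi_1$. So $|\mu_m[\chi_1]|$ is at most the probability that there is no separating loop, and on that event $\eta(x)=0$.
\end{proof}

\subsection{States on Spin Chains}\label{sec:states}

For a countable set $I$, let $\calA_I$ be the $C^*$-algebra generated by the \textbf{local} operators, that is, by the operators on $V^{\otimes F}$ with $F\subset I$ finite. A \textbf{state} on $\calA_I$ is the same as a consistent family of density matrices on these spaces. Their diagonal entries define a probability measure on $\{1,2,3\}^I$, which we call the \textbf{law} of the state. We write $\rho(A)$ for the value of a state $\rho$ on an operator, and $\rho[\,\cdot\,]$ for its law.

The group $\SU(3)$ acts on $\calA_I$ by conjugation on all factors simultaneously. The law of an $\SU(3)$-invariant state is invariant under permutations of the colours. We write $\theta$ for the shift of $\calA_\bbZ$ that sends the factor $x$ to the factor $x+1$, and also for the corresponding shift $(\theta c)_x=c_{x+1}$ of sequences.

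We use two standard facts, for which we refer to \cite[Secs.~2.3 and 4.3]{BR}.
\begin{itemize}
\item \emph{The GNS representation.} For any state $\rho$, the algebra can be represented on a Hilbert space with a cyclic unit vector $\Psi$ such that $\rho(A)=\langle\Psi,A\Psi\rangle$. If $\alpha$ is an automorphism preserving $\rho$, there is a unitary $S$ with $S\Psi=\Psi$ and $SAS^*=\alpha(A)$.
\item \emph{The ergodic decomposition.} A $\theta$-invariant state on $\calA_\bbZ$ can be written as $\int\rho\,d\mathbf P(\rho)$ for a unique probability measure $\mathbf P$ on ergodic states. For an ergodic state $\rho$ and a self-adjoint local operator $A$, the averages $Y_n=\frac1n\sum_{k<n}\theta^k(A)$ satisfy $\rho\big((Y_n-\rho(A))^2\big)\to0$. In particular, the law of $\rho$ is ergodic.
\end{itemize}

\section{The Track Insertion Lemma}\label{sec:insertion}

We now insert an additional track, labelled $*$, between the tracks $0$ and $1$. Extend $\theta$ to $\calA_{\bbZ\cup\{*\}}$ by letting it fix the factor $*$. For $t>0$ and $k\in\bbZ$, set
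\begin{equation}\label{eq:U}
U_k=\frac{t+iP_{*k}}{\sqrt{1+t^2}} .
\end{equation}
This is a unitary multiple of $R_{*k}(it)$, and $\|U_k-1\|\le1/t$. The goal of this section is the following statement.

\begin{thm}[Track insertion]\label{thm:insertion}
Let $\mu$ be a cylinder limit. There exist a $\theta$-invariant state $\omega$ on $\calA_\bbZ$ and, for every integer $t\ge1$, a state $\nu_t$ on $\calA_{\bbZ\cup\{*\}}$ such that
\begin{itemize}
\item[(i)] $\omega$ and $\nu_t$ are $\SU(3)$-invariant, and the law of $\omega$ is that of $(c_x)_{x\in\bbZ}$ under $\mu$;
\item[(ii)] $\nu_t$ agrees with $\omega$ on $\calA_{\{x\ge1\}}$ and on $\calA_{\{x\le0\}}$;
\item[(iii)] $\nu_t$ is invariant under the automorphism $\alpha(A)=U_1^*\,\theta(A)\,U_1$;
\item[(iv)] $|\nu_t(A)-\omega(A)|\le 2r\|A\|/t$ for every $r\geq1$ and every $A\in\calA_{\{-r+1,\dots,r\}}$.
\end{itemize}
\end{thm}

Point (ii) is the analogue of the independence of the extension in \cite{HM}, and (iii) expresses the track-exchange. The underlying principle is Baxter's $Z$-invariance \cite{Bax78}. Density matrices with arbitrary spectral parameters, like those below, are classical in the study of integrable spin chains \cite{JMN,GKS}, and a site with a large spectral parameter is the integrable Kondo impurity of \cite{AJ}. We need none of the analyticity assumptions that usually accompany these constructions.

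\subsection{Exchanging tracks on the cylinder}

Fix $m$. Applying \eqref{eq:YB} once for each factor of $\calH$ gives the track-exchange relation
\begin{equation}\label{eq:exchange}
L_2(s)L_1(t)=U\,L_1(t)L_2(s)\,U^*,\qquad s,t\in\mathbb R,
\end{equation}
where $U$ is any unitary multiple of $R_{12}(i(t-s))$. Such a multiple exists because the two eigenvalues $i(t-s)\pm1$ have the same modulus.

\begin{lemma}\label{lem:commute}
For each $t\in\mathbb R$, there is $\lambda(t)>0$ such that $\Omega$ and $\Omega'$ are eigenvectors of $\calE_t$ and of its adjoint, respectively, with eigenvalue $\lambda(t)$.
\end{lemma}

\begin{proof}
We have
\[
\calE_t\circ\calE_s(Y)=\tr_{12}\big(L_1(t)L_2(s)\,Y\,L_2(s)^*L_1(t)^*\big).
\]
The unitary $U$ in \eqref{eq:exchange} commutes with $Y$ and acts only on the factors being traced out. Hence $\calE_t$ commutes with $\calE_0$, and the eigenvector property follows from the simplicity of $\lambda(0)$. Both eigenvalues equal $\tr(\Omega'\calE_t(\Omega))$, which is positive because $\Omega$ and $\Omega'$ are positive definite.
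\end{proof}

Consider an ordered list of distinct labels $s_1,\dots,s_n$, carrying real parameters $t_1,\dots,t_n$. Put $\mathbf L=L_{s_1}(t_1)\cdots L_{s_n}(t_n)$, and define an operator on the tensor product of the corresponding copies of $V$ by
\[
D_m(s_1,\dots,s_n)=\frac{\tr_{\calH}\big(\Omega^{1/2}\,\mathbf L^*\,\Omega'\,\mathbf L\,\Omega^{1/2}\big)}{\lambda(t_1)\cdots\lambda(t_n)} .
\]

\begin{lemma}\label{lem:D}
The operator $D_m(s_1,\dots,s_n)$ is an $\SU(3)$-invariant density matrix with the following properties.
\begin{itemize}
\item[(a)] Tracing out the first or the last label of the list gives the operator of the shortened list.
\item[(b)] Interchanging two adjacent labels $s_j,s_{j+1}$ in the list replaces $D_m$ by $UD_mU^*$, where $U$ is a unitary multiple of $R_{s_js_{j+1}}(i(t_j-t_{j+1}))$.
\item[(c)] If all the parameters are $0$, its diagonal entries are the probabilities \eqref{eq:row}.
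\end{itemize}
\end{lemma}

\begin{proof}
Positivity is clear from the definition. Invariance under $\SU(3)$ follows from that of $\mathbf L$, $\Omega$ and $\Omega'$.

Tracing out $s_1$ removes $L_{s_1}$ and applies the adjoint of $\calE_{t_1}$ to $\Omega'$. Tracing out $s_n$ removes $L_{s_n}$ and applies $\calE_{t_n}$ to $\Omega$. So (a) follows from Lemma~\ref{lem:commute}. Iterating (a) shows that the trace is $\tr(\Omega'\Omega)=1$.

By \eqref{eq:exchange}, the interchange in (b) replaces $\mathbf L$ by $U\mathbf LU^*$. Since $U$ does not act on $\calH$, this proves (b). Point (c) is obtained by expanding the definition.
\end{proof}

\subsection{Passing to the plane}

\begin{proof}[Proof of Theorem~\ref{thm:insertion}]
Give the parameter $0$ to every label in $\bbZ$, and the parameter $t$ to the label $*$. Start from a sequence of values of $m$ along which $\mu_m\to\mu$. By a diagonal argument, we may assume that the matrices $D_m$ converge for all finite lists of these labels and all integers $t\ge1$. The limits still satisfy Lemma~\ref{lem:D}.

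By (a), the lists of consecutive integers define a $\theta$-invariant state $\omega$. In the same way, the lists of consecutive integers with $*$ inserted between $k$ and $k+1$ define a state $\nu^{(k)}$. Set $\nu_t=\nu^{(0)}$. Point (i) follows from Lemma~\ref{lem:D}. By (a), the state $\nu^{(k)}$ agrees with $\omega$ on $\calA_{\{x>k\}}$ and on $\calA_{\{x\le k\}}$, which gives (ii).

Property (b) and a relabelling of the tracks give, respectively,
\[
\nu^{(k)}(A)=\nu^{(k-1)}(U_k^*AU_k)\qquad\text{and}\qquad\nu^{(1)}(\theta(A))=\nu^{(0)}(A).
\]
Combining these for $k=1$ proves (iii). Iterating the first identity gives $\nu^{(0)}(A)=\nu^{(-r)}(W^*AW)$, where $W=U_0U_{-1}\cdots U_{-r+1}$ satisfies $\|W-1\|\le r/t$. Since $\nu^{(-r)}(A)=\omega(A)$ for $A$ as in (iv), this proves (iv).
\end{proof}

\section{Delocalisation}\label{sec:proof}

Fix a cylinder limit $\mu$, and let $\omega$ and $\nu_t$ be given by Theorem~\ref{thm:insertion}. For $x\in\bbZ\cup\{*\}$, put $q_x=\ind[c_x=1]-\ind[c_x=2]$. For $k\geq0$, write $\eta_k=\eta(ke_1)=q_1+\dots+q_k$. We prove Theorem~\ref{thm:main} in the following one-dimensional form.

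\begin{thm}\label{thm:row}
For every $K\geq0$, we have $\displaystyle\frac1n\sum_{k=1}^n\mu\big[\,|\eta_k|\le K\,\big]\to0$ as $n\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:row}]
Let $N_k$ be the number of $j\in[-n,n]$ with $|\eta(je_1+ke_2)|\le K$. The values of $\eta$ at any two such points differ by at most $2K$. By translation invariance,
\[
\mu[N_k^2]\le\sum_{j,j'=-n}^{n}\mu\big[\,|\eta_{|j-j'|}|\le2K\,\big],
\]
which is $o(n^2)$ and does not depend on $k$. Hence $\sum_{|k|\le n}\mu[N_k]=o(n^2)$, as required.
\end{proof}

\subsection{Flat phases and general strategy}

We first define the level of a flat height function in a way that uses only one half of the row.

Let $s=(s_1,s_2,\dots)$ be a sequence in $\{-1,0,1\}$, and consider the empirical measures $\frac1n\sum_{k\le n}\delta_{s_1+\dots+s_k}$. Suppose that they converge to a probability measure on $\bbZ$ which is symmetric about some point. This point is then unique and lies in $\frac12\bbZ$, and we denote it by $z(s)$. In all other cases we set $z(s)=\partial$, with the conventions $-\partial=\partial$ and $\partial+y=\partial$. For every sequence,
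\begin{equation}\label{eq:cocycle}
z(s_1,s_2,\dots)=s_1+z(s_2,s_3,\dots).
\end{equation}
Define the \textbf{levels} to the right and to the left of the origin, and the event that the height is flat, by
\[
z^+=z(q_1,q_2,\dots),\qquad z^-=z(q_0,q_{-1},\dots),\qquad\calL=\{z^+\ne\partial\}.
\]

\begin{lemma}\label{lem:symmetric}
If $s$ is a stationary random sequence with $z(s)\ne\partial$ almost surely, then the law of $z(s)$ is symmetric about $0$.
\end{lemma}

\begin{proof}
Let $F$ be bounded and odd. By \eqref{eq:cocycle}, we have $z(s_{k+1},s_{k+2},\dots)=z(s)-(s_1+\dots+s_k)$. By the definition of $z$, the average of $F(z(s_{k+1},s_{k+2},\dots))$ over $k\le n$ therefore tends to $0$. By stationarity, each term has the same mean as $F(z(s))$, so this mean is $0$.
\end{proof}

The next lemma says that any failure of Theorem~\ref{thm:row} is detected by $\calL$. It does not use the star-triangle relation, and we give its proof at the end of the section.

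\begin{lemma}\label{lem:flat}
Under $\mu$, the following hold.
\begin{itemize}
\item[(a)] Almost surely, $z^+=-z^-$.
\item[(b)] Up to null sets, $\calL$ is invariant under permutations of the colours.
\item[(c)] If $\mu[\calL]=0$, then the conclusion of Theorem~\ref{thm:row} holds.
\end{itemize}
\end{lemma}

It remains to show that $\mu[\calL]=0$. To this end, we study under $\nu_t$ the jump of the level across the additional track,
\[
J=z^-+q_*+z^+ .
\]
On the one hand, $J$ is conserved when the track is moved, and this will rule out $J=1$. On the other hand, for large $t$ the track barely disturbs the row, so that $J=q_*$ on most of $\calL$.

\subsection{The jump across the additional track}

\begin{prop}\label{prop:nojump}
For every integer $t\ge1$, we have $\nu_t[J=1]=0$.
\end{prop}

\begin{proof}
Work in the GNS representation of $\nu_t$, and let $S$ be the unitary implementing $\alpha$. The diagonal operators form the algebra of continuous functions on $\{1,2,3\}^{\bbZ\cup\{*\}}$. By the spectral theorem, every bounded Borel function $F$ on this space also defines an operator. The identities
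\begin{equation}\label{eq:Borel}
SFS^*=U_1^*\,(F\circ\theta)\,U_1\qquad\text{and}\qquad P_{*1}FP_{*1}=F\circ\tau,
\end{equation}
where $\tau$ exchanges $c_*$ and $c_1$, extend from continuous to bounded Borel functions by a monotone class argument.

By \eqref{eq:cocycle},
\[
J=z(q_0,q_{-1},\dots)+(q_*+q_1)+z(q_2,q_3,\dots)=z(q_1,q_0,\dots)+q_*+z(q_2,q_3,\dots).
\]
The first expression shows that $J\circ\tau=J$, and the second that $J\circ\theta=J$. By \eqref{eq:U} and \eqref{eq:Borel}, the projection $\ind[J=1]$ commutes with $S$. Thus the vector $\xi=\ind[J=1]\Psi$ satisfies $S\xi=\xi$.

Suppose that $\xi\ne0$. Let $\mathbf Q$ be the law of $\nu_t$ conditioned on $\{J=1\}$, so that
\[
\mathbf Q[F]=\langle\xi,F\xi\rangle/\|\xi\|^2 .
\]
If $F$ depends only on $(c_x)_{x\ge1}$, or only on $(c_x)_{x\le-1}$, then $F\circ\theta$ commutes with $U_1$. In this case $SFS^*=F\circ\theta$, and hence $\mathbf Q[F\circ\theta]=\mathbf Q[F]$. So each of the sequences $(c_1,c_2,\dots)$ and $(c_0,c_{-1},\dots)$ is stationary under $\mathbf Q$. By Lemma~\ref{lem:symmetric}, both $z^+$ and $z^-$ have symmetric laws under $\mathbf Q$.

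However, $z^++z^-=1-q_*\ge0$ holds $\mathbf Q$-almost surely. Let $F$ be bounded, odd and strictly increasing. Then $F(z^+)\ge F(-z^-)$, and both sides have mean $0$. So $z^+=-z^-$ almost surely, which means that $c_*=1$ almost surely. In other words, the projection $\Pi=\ind[c_*=1]$ fixes $\xi$.

Since $S\xi=\xi$, the projection $S\Pi S^*=U_1^*\Pi U_1$ also fixes $\xi$. So $\Pi$ fixes both $\xi$ and $U_1\xi$, and by \eqref{eq:U} it fixes $P_{*1}\xi$. This says that $c_1=1$ holds $\mathbf Q$-almost surely. By stationarity, $c_x=1$ for all $x\ge1$. But then $z^+=\partial$, which contradicts $J=1$.
\end{proof}

\begin{prop}\label{prop:jump}
We have $\displaystyle\liminf_{t\to\infty}\nu_t[J=1]\ge\tfrac13\,\mu[\calL]$.
\end{prop}

\begin{proof}
Fix $\eps>0$. Choose $r$ and functions $f^+$ of $(c_1,\dots,c_r)$ and $f^-$ of $(c_{-r+1},\dots,c_0)$ such that $\mu[f^\pm\ne z^\pm]\le\eps$. By Theorem~\ref{thm:insertion}(ii), the same bounds hold under $\nu_t$. By Lemma~\ref{lem:flat}(a), $\mu[f^+\ne-f^-]\le2\eps$. Theorem~\ref{thm:insertion}(iv) then gives
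\[
\nu_t[z^+\ne-z^-]\le2\eps+\nu_t[f^+\ne-f^-]\le4\eps+2r/t .
\]

The event $\calL$ depends only on $(c_x)_{x\ge1}$, and this sequence has the same law under $\nu_t$ as under $\mu$. By Lemma~\ref{lem:flat}(b) and the colour symmetry of $\nu_t$, we get
\[
\nu_t[\calL\cap\{c_*=1\}]=\tfrac13\mu[\calL].
\]
On this event, $z^+=-z^-$ implies $J=1$. Hence $\nu_t[J=1]\ge\frac13\mu[\calL]-4\eps-2r/t$. Let $t\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:row}}

\begin{proof}[Proof of Theorem~\ref{thm:row}]
Propositions~\ref{prop:nojump} and~\ref{prop:jump} together give $\mu[\calL]=0$. The theorem follows from Lemma~\ref{lem:flat}(c).
\end{proof}

Only Lemma~\ref{lem:flat} is left to prove. Its first step is a classical dichotomy for cocycles (see \cite{Sch}). The second is a version of the relation between string order and symmetry from \cite{PG}. We include both arguments.

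\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Write $\omega=\int\rho\,d\mathbf P(\rho)$ for the ergodic decomposition. By uniqueness, $\mathbf P$ is $\SU(3)$-invariant. Call $\rho$ \emph{rough} if $\frac1n\sum_{k\le n}\rho[\eta_k=j]\to0$ for every $j\in\bbZ$, and \emph{flat} otherwise.

\medskip\noindent\textbf{Step 1:} \emph{If $\rho$ is flat, there is a measurable integer-valued function $G$ such that $\eta_k=G\circ\theta^k-G$ almost surely, for all $k$.}

The map $T(c,j)=(\theta c,\,j+q_1(c))$ preserves the product of the law of $\rho$ with the counting measure on $\bbZ$. By the mean ergodic theorem, the Ces\`aro averages of $\ind[j=0]\circ T^k$ converge in $L^2$ to a $T$-invariant function $F$. Testing against $\ind[j=j_0]$ shows that $F=0$ would make $\rho$ rough. So $F\ne0$, and by ergodicity $F(c,\cdot)$ is a non-zero element of $\ell^2(\bbZ)$ for almost every $c$. Let $G(c)$ be the smallest maximiser of $|F(c,\cdot)|$. The invariance of $F$ gives $G(\theta c)=G(c)+q_1(c)$.

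\medskip\noindent\textbf{Step 2:} \emph{$\mathbf P$-almost every flat $\rho$ is $\SU(3)$-invariant.}

For $g\in\SU(3)$, let $g_n$ be the local unitary that acts as $g$ on each of the factors $1,\dots,n$. Suppose that an ergodic state $\rho$ is not invariant under $g$. Choose a self-adjoint local operator $A$ whose conjugate $A^g$ satisfies $\rho(A^g)\ne\rho(A)$. Let $Y_n$ and $Y_n^g$ be the averages of those translates of $A$ and $A^g$ that are supported in $\{1,\dots,n\}$, so that $Y_ng_n=g_nY_n^g$. By ergodicity and the Cauchy--Schwarz inequality,
\[
\rho(A)\rho(g_n)+o(1)=\rho(Y_ng_n)=\rho(g_nY_n^g)=\rho(A^g)\rho(g_n)+o(1).
\]
Hence $\rho(g_n)\to0$.

Let $B$ be the set of ergodic states that are not $\SU(3)$-invariant, and set $\omega_B=\int_B\rho\,d\mathbf P(\rho)$. This functional is $\SU(3)$-invariant. Fix $g=\mathrm{diag}(e^{i\varphi},e^{-i\varphi},1)$ with $\varphi\in(0,2\pi)$. Since $g$ is not central, its conjugates generate $\SU(3)$. For $\rho\in B$, the set of $u\in\SU(3)$ such that $ugu^{-1}$ preserves $\rho$ is therefore contained in the zero set of a non-zero real-analytic function, and has Haar measure $0$. By dominated convergence,
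\[
\omega_B(g_n)=\int_B\int_{\SU(3)}\rho\big((ugu^{-1})_n\big)\,du\,d\mathbf P(\rho)\xrightarrow[n\to\infty]{}0 .
\]
Now $g_n=e^{i\varphi\eta_n}$. By Fourier inversion, $\int_B\rho[\eta_n=j]\,d\mathbf P(\rho)\to0$ for every $j$. On the other hand, Step~1 shows that $(\eta_n)$ is tight under every flat $\rho$. By Fatou's lemma, the flat states in $B$ form a $\mathbf P$-null set.

\medskip\noindent\textbf{Step 3:} \emph{Conclusion.}

Let $\rho$ be flat and $\SU(3)$-invariant, and let $G$ be as in Step~1. By Birkhoff's theorem, the empirical measure of $(\eta_k)$ converges almost surely to the law of $G$, translated by $-G(c)$. Exchanging the colours $1$ and $2$ preserves the law of $\rho$ and changes the sign of $\eta$. So the law of $-G$ is a translate of the law of $G$. Equivalently, the latter is symmetric about some $b\in\frac12\bbZ$, and therefore $z^+=b-G$. Since $q_0+\dots+q_{1-k}=G-G\circ\theta^{-k}$, the same argument gives $z^-=G-b$. Thus $\rho[\calL]=1$ and $z^+=-z^-$ almost surely.

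Now let $\rho$ be rough. The event $\calL$ is shift-invariant by \eqref{eq:cocycle}, so it has probability $0$ or $1$. If it had probability $1$, then $\eta_k=z^+-z^+\circ\theta^k$ would be tight, contradicting roughness. So $z^+=\partial$ almost surely, and likewise $z^-=\partial$.

This proves (a), and shows that $\mu[\calL]=\mathbf P[\rho\text{ is flat}]$. Point (c) then follows by dominated convergence.

Finally, let $\pi$ be a permutation of the colours. By Step~2, almost every flat $\rho$ gives full probability to $\pi\calL$, so $\calL\subset\pi\calL$ up to a $\mu$-null set. The two events have the same probability under $\mu$, which proves (b).
\end{proof}

\paragraph{Statement on the use of AI.} This paper was developed and written by an AI system.

\end{document}
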